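\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\D}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\diag}{\operatorname{diag}}

\title{On the number of graphs that are determined\\ by their distance spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A connected graph is determined by its distance spectrum if no other graph
has a distance matrix with the same eigenvalues. Computer enumeration
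suggests that most graphs have this property, but it has been established
only for special families, such as the $e^{\Theta(\sqrt N)}$ complete
multipartite graphs on $N$ vertices. One obstacle is that the distance
spectrum need not reveal even the number of edges or the diameter. We show
that for some constant $c>0$ and all large $N$, at least $2^{cN^2}$ graphs
on $N$ vertices are determined by their distance spectrum. This is optimal
up to the value of $c$. Each of these graphs is also determined by its
distance Laplacian spectrum, and by its distance signless Laplacian
spectrum.
\end{abstract}

\section{Introduction}

How much of a graph can be recovered from eigenvalues is one of the oldest
questions of spectral graph theory. Van Dam and Haemers
\cite{vDH,Haemers} suggested that almost all graphs are determined by their
spectrum, and this can be asked for every matrix that is associated with a
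graph. A much studied example is the \emph{distance matrix} $\D(G)$ of a
connected graph $G$, introduced by Graham and Pollak \cite{GP}, whose
$(u,v)$ entry is the distance between $u$ and $v$. Its row sums are called
\emph{transmissions}. If $\operatorname{Tr}$ is the diagonal matrix of
transmissions, then $\D^L=\operatorname{Tr}-\D$ is the \emph{distance
Laplacian} and $\D^Q=\operatorname{Tr}+\D$ is the \emph{distance signless
Laplacian}. We say that $G$ is \emph{determined} by the spectrum of one of
these matrices if every connected graph with the same spectrum is isomorphic
to $G$. Which graphs are so determined, and how many, is an open problem;
see the surveys \cite{AHsurvey,HR}.

We first recall the state of this problem. Aouchiche and Hansen \cite{AH}
enumerated the cospectral graphs on up to ten vertices for all three
matrices. Jin and Zhang \cite{JZ} proved that complete multipartite graphs
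are determined by their distance spectrum, which gives
$e^{\Theta(\sqrt N)}$ examples on $N$ vertices. The same is true of
hypercubes \cite{KHI} and of several other explicit families \cite{HR}. For
the adjacency matrix, Koval and Kwan \cite{KK} obtained $e^{cN}$ graphs, and
Xiang \cite{Xiang} recently proved that almost all graphs are determined by
their adjacency spectrum together with that of the complement. These results
do not carry over to distances. The adjacency spectrum gives the number of
edges and decides regularity. In contrast, graphs with the same distance
spectrum may differ in their number of edges \cite{Heysse}, in their
diameter and average distance \cite{Abiad}, and in whether all their
transmissions are equal \cite{TR}.

\noindent Our main result is the following.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that for all sufficiently large $N$ there are
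at least $2^{cN^2}$ pairwise non-isomorphic connected graphs on $N$
vertices, each of which is determined by the spectrum of $\D$, by the
spectrum of $\D^L$, and by the spectrum of $\D^Q$.
\end{theorem}

There are at most $2^{N^2/2}$ graphs in all. So for each of the three
matrices, the number of graphs determined by its spectrum is
$2^{\Theta(N^2)}$. We know of no superexponential lower bound in the
literature for any of them.

A few comments on the theorem are in order.
\begin{enumerate}
\item Each spectrum is used on its own, and the competitor may be any
connected graph.
\item The graphs are regular and have diameter two. On the way we show that
the distance spectrum does recognize regular graphs whose complement has
degree at most $N/100$. By \cite{TR}, it does not recognize equal
transmissions in general.
\item The graphs contain a random part on a linear number of vertices. We
never read its edges off the spectrum. Its uniqueness follows from an
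integrality argument.
\item The constant $c$ is very small, and we do not prove that almost all
graphs are determined by their distance spectrum. We return to this in
Section~\ref{sec:further}.
\end{enumerate}

\subsection{Techniques}

A direct analysis of $\D$ is difficult, because a competitor may have a
large diameter. We therefore relate the problem to a more accessible one. In
Section~\ref{sec:relate} we show that it suffices to find many graphs
$\Gamma$ that are \textbf{regular}, have degree $d\le N/100$, and are
determined by their adjacency spectrum. Their complements then satisfy
Theorem~\ref{thm:main}.

Our graph $\Gamma$ consists of a \textbf{core} and a bounded number of
\textbf{gadgets}. Each gadget is a near-clique that hangs from one of a few
\emph{roots} in the core. There are only $O(1)$ edges between these pieces,
so the Laplacian has a few eigenvalues of order $1/d$. We expand them to
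second order and conclude that a cospectral graph has the same gadgets,
attached in the same way. Once the gadgets are known, the characteristic
polynomial gives the number of walks of each length between any two roots of
the core. This is enough to identify the core, provided that the vectors of
walk counts from the roots generate the integer lattice on its random part.
In Section~\ref{sec:core} we show that this holds for $2^{\Omega(N^2)}$
cores, with a bounded number of roots.

Several ingredients have a history. The plan of first confining the
competitor to a structured class and then decoding it is used in \cite{KK}.
That a known part of an operator and one spectrum can determine the rest
goes back to Hochstadt and Lieberman \cite{HL}. The use of walk vectors to
force an orthogonal matrix to be integral is due to Wang and Xu \cite{WX},
and the view of the walk lattice as a $\Z[x]$-module appears in the work of
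Van Werde \cite{VW}. Xiang \cite{Xiang} treats all primes at once by
combining a determinant bound with anti-concentration, and we use a simple
version of that idea. We also use arguments of Odlyzko \cite{Odlyzko} and
Hal\'asz \cite{Halasz}, the row-by-row exposure of Costello, Tao and Vu
\cite{CTV}, and Parter's argument on multiple eigenvalues \cite{Parter}. We
prove all of these in the form that we need.

Throughout, $A(\cdot)$ is the adjacency matrix, $J$ and $\one$ are the
all-ones matrix and vector, $\one_W$ is the indicator vector of a set $W$,
and $e_u$ is a standard basis vector. Unless we say otherwise,
``cospectral'' refers to adjacency matrices. We use interlacing, the
Perron--Frobenius theorem, and the following standard facts \cite{BH}. A
graph that is cospectral with a $d$-regular graph is $d$-regular and has the
same number of components, and the two complements are cospectral. We also
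use Smith's theorem \cite{Smith}: a connected graph with exactly one
positive eigenvalue is complete multipartite.

\section{Relating the distance and the adjacency spectra}\label{sec:relate}

Let $\Gamma$ be a $d$-regular graph on $N$ vertices with $1\le d\le N/100$,
and let $G$ be its complement. Then $G$ has diameter two, and
$\D(G)=J-I+A(\Gamma)$. The next proposition shows that every competitor of
$G$ has the same form.

\begin{proposition}\label{prop:relate}
Suppose that a connected graph $G'$ has the same spectrum as $G$ for one of
$\D,\D^L,\D^Q$. Then the complement of $G'$ is $d$-regular and cospectral
with $\Gamma$.
\end{proposition}

\begin{proof}
Write $\D(G')=J-I+M$. The entries of $M$ are nonnegative integers. Let $r_u$
be its row sums, let $\bar r$ be their average, and put
\[
Y=\sum_{u,v}M_{uv}(M_{uv}-1)\ge0,\qquad V=\sum_u(r_u-\bar r)^2\ge 0 .
\]
It suffices to prove that $Y=V=0$ and $\bar r=d$. Indeed, $M$ is then the
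adjacency matrix of the complement of $G'$, this graph is $d$-regular, and
each of the three spectra determines the spectrum of $M$. Note that
\begin{equation}\label{eq:trace}
\operatorname{tr}\D(G')^2=N(N-1)+3N\bar r+Y .
\end{equation}

For $\D^L$ and $\D^Q$ the trace gives $\bar r=d$. The trace of the square is
$N(N-1+d)^2+V+\operatorname{tr}\D(G')^2$, and comparison with $G$ gives
$V+Y=0$.

Now consider $\D$. Here \eqref{eq:trace} gives only $d-\bar r=Y/(3N)$. All
eigenvalues lie in $[-d-1,\lambda]$, where $\lambda=N-1+d$. Hence
$(\lambda-\D(G'))(\D(G')+d+1)$ is positive semidefinite. Its quadratic form
at $\one$ equals $N(d-\bar r)(N+\bar r+d)-V$, and so
\begin{equation}\label{eq:VY}
V\le \tfrac13(N+2d)Y\le 0.34\,NY .
\end{equation}

We next bound $Y$ from above. Summing the triangle inequality for $u,v$ over
all intermediate vertices gives $M_{uv}-1\le(r_u+r_v)/N$. Therefore
\[
NY\le 2\sum_{(u,v):\,M_{uv}\ge2}M_{uv}\,r_u .
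\]
Call $u$ \emph{remote} if $r_u>N/5$, and let $\Sigma$ be the sum of $r_u^2$
over the remote vertices. The terms with $u$ remote contribute at most
$\Sigma$ to the last sum. If $u$ is not remote and $M_{uv}\ge2$, then
$r_v\ge4N/5\ge4r_u$, so these terms contribute at most $\Sigma/4$. Thus
$NY\le2.5\,\Sigma$.

A remote vertex has $\bar r\le d\le r_u/20$, so $V\ge0.9\,\Sigma$. With
\eqref{eq:VY} we get $0.9\,\Sigma\le0.85\,\Sigma$. Hence $\Sigma=0$, and
then $Y=V=0$ and $\bar r=d$.
\end{proof}

\section{The Random Core}\label{sec:core}

In this section we build the part of $\Gamma$ that carries the information.

\begin{definition}
A graph $H$ with a set of roots is \emph{generated by its roots} if the
vectors $A(H)^ke_v$, where $k\ge0$ and $v$ is a root, generate the group
$\Z^{V(H)}$.
\end{definition}

We need exact control of the degrees, and we get it by placing the
randomness in the signs of a double cover. Fix integers $\kappa\ge5$ and
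$\omega\ge1$, put $\zeta=\omega+\kappa-2$, and let $n$ be large. Choose
disjoint sets $Z_3,\dots,Z_\kappa\subseteq\{2,\dots,n-1\}$ with $2\in Z_3$,
where $Z_4$ and $Z_5$ have size $2\zeta$ and the others have size $\zeta$.
Define vectors in $\{0,\pm1\}^n$ by
\[
\sigma_1=\one_{Z_3}-e_1,\quad \sigma_2=\one_{Z_3}-e_2,\quad
\sigma_4=\one_{Z_4}-\one_{Z_3},\quad \sigma_5=\one_{Z_5}-\one_{Z_3},
\]
and $\sigma_i=\one_{Z_i}$ for the remaining $i\le\kappa$. Their sum is $-1$
in coordinate $1$, is $0$ in coordinate $n$, and is $0$ or $1$ elsewhere.

Define a symmetric matrix $M$ of order $n+\kappa$ as follows. For distinct
$u,w\le n$ let $M_{uw}=0$ if $|u-w|=1$, and $M_{uw}=1$ otherwise. Let
$M_{u,n+i}=1+\sigma_i(u)$. The lower right $\kappa\times\kappa$ block is
$\diag(1,1,0,\dots,0)$. For $u\le n$ choose $M_{uu}\in\{0,1\}$ so that row
$u$ sums to $n+\kappa-2$, which is possible by the last paragraph. Each of
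the last $\kappa$ rows sums to $n+\kappa-2+\omega$.

A \emph{signing} is a symmetric matrix $\hat S$ with the same diagonal as
$-M$, whose off-diagonal entries are $\pm1$ where $M$ is $1$, and $0$ where
$M$ is $0$ or $2$. We write $S$ for its upper left $n\times n$ block, and
$b_1,\dots,b_\kappa\in\{0,\pm1\}^n$ for the columns of its upper right
block. A signing defines a graph $H$ by
\[
A(H)=\frac12\begin{pmatrix}M+\hat S&M-\hat S\\ M-\hat S&M+\hat S\end{pmatrix}.
\]
Its roots $v_1,\dots,v_K$, where $K=2\kappa$, are the two copies of each of
the last $\kappa$ indices. Put $a=n+\kappa-1$. Then $H$ has $2a+2$ vertices,
the roots have degree $a-1+\omega$, and all other vertices have degree
$a-1$.

\begin{proposition}\label{prop:core}
There is an absolute constant $\kappa$ such that for every fixed $\omega$
and all large $n$, at least $2^{\binom{n-1}2-n}$ choices of $S$ extend to a
signing for which $H$ is generated by its roots.
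\end{proposition}

We prove this by looking at eigenvectors over finite fields. A \emph{type}
is a pair $(p,\varphi)$, where $p$ is a prime and $\varphi\in\F_p[x]$ is
monic and irreducible. It is \emph{odd} if $p$ is. An eigenvector of this
type is an eigenvector over the field $\F_p[x]/(\varphi)$ whose eigenvalue
is the class of $x$. Orthogonality refers to the standard bilinear form.

Let $B$ be a symmetric integer matrix of order $j$, let $\mathcal B$ be a
set of integer vectors, and let $\Lambda$ be the group generated by the
vectors $B^kb$ with $b\in\mathcal B$. Call a type \emph{bad} if some
eigenvector of $B$ of that type is orthogonal to $\mathcal B$. The
annihilator of $\Lambda$ in $\F_p^j$ is $B$-invariant. So $\Lambda$ spans
$\F_p^j$ if and only if no type $(p,\varphi)$ is bad. In particular,
$\Lambda=\Z^j$ if and only if there is no bad type.

\begin{lemma}\label{lem:few}
Suppose that $B$ and the vectors of $\mathcal B$ have entries in
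$\{0,\pm1\}$, and that all bad types are odd. Then there are at most $j^3$
bad types.
\end{lemma}

\begin{proof}
As $\Lambda$ spans $\F_2^j$, there are $j$ linearly independent vectors
$B^kb$ with $k<j$. Each has norm at most $j^j$, so
$|\Z^j/\Lambda|\le j^{j^2}$. View $\Z^j/\Lambda$ as a $\Z[x]$-module in
which $x$ acts as $B$. If $f$ is an eigenvector that makes $(p,\varphi)$
bad, then $w\mapsto w^\top f$ maps this module onto the simple module
$\F_p[x]/(\varphi)$. Distinct types give non-isomorphic simple modules, and
there are at most $j^2\log_2j$ composition factors.
\end{proof}

From now on the $\binom{n-1}2$ signs of $S$ are independent and uniform, and
$S_j$ is the upper left $j\times j$ block of $S$. Call $S_j$ \emph{spread}
if for every $W\subseteq[j]$ with $|W|\le\sqrt j$, the submatrix with
columns in $W$ and rows outside $W$ has rank $|W|$ modulo every odd prime.

\begin{lemma}\label{lem:spread}
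For $j$ larger than an absolute constant, $S_j$ is spread with probability
at least $1-2^{-j/2}$.
\end{lemma}

\begin{proof}
Fix $W$ and an odd prime $p$. At least $j-3|W|$ rows of the submatrix
consist of independent signs. A subspace of dimension less than $|W|$
contains at most $2^{|W|}$ sign vectors. Exposing these rows column by
column, we see that the rank is deficient with probability at most
$|W|2^{4|W|-j}$. If the rank is full modulo $3$, then some maximal minor is
a nonzero integer of absolute value at most $j^{\sqrt j}$, so larger primes
need not be considered. A union bound over $2^{O(\sqrt j\log j)}$ pairs
$(W,p)$ completes the proof.
\end{proof}

By a \emph{sign vector} of length $j$ we now mean a random vector that is
zero on a prescribed set of at most $j^{1/4}$ coordinates, and has
independent uniform signs elsewhere.

\begin{lemma}\label{lem:anti}
There is an absolute constant $r$ with the following property. Let $j\ge r$
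and let $S_j$ be spread. For each of at most $j^3$ odd types, fix a nonzero
subspace of the eigenspace of $S_j$ of that type.
\begin{enumerate}
\item[(a)] If all the subspaces have dimension at least $r$, then with
probability at least $0.9$ a sign vector is orthogonal to none of them.
\item[(b)] Given $r$ independent sign vectors, with probability at least
$0.9$ none of the subspaces is orthogonal to all $r$ vectors.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a subspace of type $(p,\varphi)$ and dimension $k$. The sum of its
Galois conjugates is defined over $\F_p$. This gives an $S_j$-invariant
subspace $U\subseteq\F_p^j$ of dimension $\rho=k\deg\varphi$, and an integer
vector is orthogonal to $U$ exactly when it is orthogonal to the original
subspace. We claim that a sign vector $b$ satisfies
\begin{equation}\label{eq:halasz}
\Pr[b\perp U]\le\max\bigl\{j^{-4},\,(1/p+j^{-1/8})^{\rho/2}\bigr\}.
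\end{equation}

Let $|W|\le\sqrt j$, and let $U_W$ consist of the vectors of $U$ that are
supported on $W$. The projection of $U$ to the coordinates outside $W$ has
rank $\rho-\dim U_W$. Since $S_j$ is spread and $S_jU_W\subseteq U$, this
rank is also at least $\dim U_W$. So it is at least $\rho/2$.

Taking for $W$ the zero set of $b$ gives $\Pr[b\perp U]\le2^{-\rho/2}$, which
proves \eqref{eq:halasz} when $\rho\ge8\log_2j$. Otherwise put
$s=\lceil j^{1/4}\rceil$. We can greedily find disjoint sets
$W_1,\dots,W_s$ of size $\lceil\rho/2\rceil$, outside the zero set of $b$,
such that $U$ projects onto each $\F_p^{W_l}$. With $f$ uniform in $U$,
Fourier inversion and H\"older's inequality give
\[
\Pr[b\perp U]\le\E\prod_{l=1}^s\prod_{u\in W_l}
\Bigl|\cos\frac{2\pi f_u}p\Bigr|
\le\Bigl(\frac1p\sum_{x\in\F_p}\Bigl|\cos\frac{2\pi x}p\Bigr|^s\Bigr)^{\lceil\rho/2\rceil}.
\]
As $p$ is odd, the average in parentheses equals
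\[
\frac1p\sum_{|x|<p/2}\cos^s\frac{\pi x}p
\le\frac1p+\int_{-\infty}^\infty e^{-\pi^2sx^2/2}\,dx\le\frac1p+j^{-1/8}.
\]
This proves \eqref{eq:halasz}.

In both (a) and (b), a given type therefore causes failure with probability
at most $\max\{j^{-4},(1/p+j^{-1/8})^{r\deg\varphi/2}\}$. There are at most
$p^e$ types with prime $p$ and degree $e$. So the total is at most
\[
j^{-1}+j^3(2j^{-1/8})^{r/2}+\sum_{p\ge3}\sum_{e\ge1}p^e(2/p)^{re/2}.
\]
If $r$ is large enough, this is below $0.1$ for all $j\ge r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:core}]
Take $r\ge20$ so large that Lemmas~\ref{lem:spread} and~\ref{lem:anti} apply
for all $j\ge r$, and put $\kappa=r^2+3$. We use twice that an eigenvector
of a tridiagonal matrix with ones next to the diagonal cannot vanish in its
first coordinate.

We first bound the multiplicities. Let $p_j$ be the probability that every
eigenspace of $S_j$ of odd type has dimension at most $r$. Clearly $p_r=1$.
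Suppose that $S_j$ has this property and is spread. Modulo $2$, the matrix
$J-S_j$ is tridiagonal with ones next to the diagonal. So no eigenvector of
$S_j$ in characteristic $2$ is orthogonal to both $e_1$ and $\one$. Every
eigenspace of dimension $r$ contains such a vector, and hence, by
Lemma~\ref{lem:few}, at most $j^3$ types have an eigenspace of dimension $r$.
By Lemma~\ref{lem:anti}(a), with probability at least $0.9$ the new column
$b\in\{0,\pm1\}^j$ of $S_{j+1}$ is orthogonal to none of these eigenspaces.

Assume that this happens. An eigenvector $(f,\gamma)$ of $S_{j+1}$ with
eigenvalue $\theta$ satisfies $(S_j-\theta)f+\gamma b=0$. Those with
$\gamma=0$ come from the old eigenspace, so the dimension grows by at most
one. If the old dimension was $r$, then pairing the equation with an old
eigenvector that is not orthogonal to $b$ gives $\gamma=0$, so the dimension
does not grow. Thus $p_{j+1}\ge0.9(p_j-2^{-j/2})$, and $p_j\ge0.8^j$ by
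induction. With probability at least $0.8^n-2^{-n/2}\ge2^{-n}$, the matrix
$S$ is spread and all its eigenspaces of odd type have dimension at most
$r$. Fix such an $S$.

Next we choose the $b_i$. Let $M_n$ be the upper left $n\times n$ block of
$M$. Over any field,
\begin{equation}\label{eq:Mgen}
\text{no eigenvector $f$ of $M_n$ is orthogonal to all of }
\one+\sigma_1,\ \one+\sigma_2,\ \one+\sigma_3 .
\end{equation}
Indeed, taking differences gives $f_1=f_2=0$. The first row of $M_n$ then
gives $\one^\top f=0$, so $f$ is an eigenvector of the tridiagonal matrix
$J-M_n$, which is impossible.

Choose the signs of $b_1,b_2,b_3$ arbitrarily. Since $\hat S\equiv M$
modulo $2$, \eqref{eq:Mgen} and Lemma~\ref{lem:few} show that at most $n^3$
types are bad for $S$ and $\{b_1,b_2,b_3\}$, and that all of them are odd.
For each of them consider the part of the eigenspace that is orthogonal to
the vectors chosen so far. Each $b_i$ has only $O(1)$ prescribed zeros. So
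by Lemma~\ref{lem:anti}(b), the next $r$ vectors can be chosen to reduce the
dimension of every such part that is nonzero. After $r$ rounds no bad type
is left.

Finally, let $(f^+,f^-)$ lie in an eigenspace of $A(H)$ of any type, and
suppose that it vanishes on the roots. Then $f^++f^-$ lies in an eigenspace
of $M$ and vanishes in the last $\kappa$ coordinates. By \eqref{eq:Mgen} it
is zero. Hence $f^+$ lies in an eigenspace of $\hat S$. Its restriction to
$[n]$ lies in an eigenspace of $S$ and is orthogonal to every $b_i$, so
$f^+=0$. Thus no type is bad for $A(H)$ and the roots.
\end{proof}

\section{The Regular Setting}\label{sec:regular}

In this section we complete $H$ to a regular graph $\Gamma$ with any given
large number $N$ of vertices. There are three ingredients: a star that
describes how the pieces are joined, a padding for the core, and the
gadgets. For each of them we prove a uniqueness statement.

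\paragraph{The star.}
Let $K=2\kappa$, and let $\omega$ be a multiple of $2^K$. For $1\le i\le K$
put $t_i=2^i$ and $m_i=\omega/t_i$, and let $R=\sum_i m_i$. The \emph{star}
is the multigraph with a center and $R$ leaves, where $m_i$ leaves (those of
\emph{class} $i$) are joined to the center by $t_i$ parallel edges. It has
$T=K\omega$ edges.

\begin{lemma}\label{lem:star}
If $\omega$ is large enough, then every loopless multigraph with the same
Laplacian spectrum as the star is isomorphic to it.
\end{lemma}

\begin{proof}
Put $b=t_K$. The Laplacian of the star has the eigenvalue $t_i$ with
multiplicity $m_i-1$, so it has at most $2K+1$ distinct eigenvalues. The
largest is at least $T$, and the second largest is at most $b$ by
interlacing. Let $L$ be the Laplacian of a multigraph with this spectrum.
This multigraph is connected and has $T$ edges. Its diameter is less than
the number of distinct eigenvalues, and it has a vertex $0$ of maximum
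degree $\Delta\ge T/2$.

Suppose that another vertex has degree $\delta>b$, and let $w$ be the number
of edges that join it to $0$. Interlacing for these two vertices gives
$(\Delta-b)(\delta-b)\le w^2\le\delta^2$. For large $\Delta$, the convex
function $x^2-(\Delta-b)(x-b)$ is negative at $x=b+1$ and at
$x=\Delta-2b-1$. So $\delta\ge\Delta-2b$ and
$w\ge\delta-b\ge\Delta-3b$. It follows that every vertex has at most $3b+1$
distinct neighbors. For large $\omega$ this contradicts the bound on the
diameter.

So all vertices other than $0$ have degree at most $b$. The largest
eigenvalue of $L$ is at most that of the signless Laplacian. Applying the
latter to the vector of degrees shows that it is at most $\Delta+b$. Thus
$\Delta\ge T-b$, and at most $b$ edges miss $0$. Let $L_0$ be $L$ without
row and column $0$. It is diagonal apart from a block of order at most $2b$,
and it has the eigenvalue $t_i$ with multiplicity at least $m_i-2>2b$. Hence
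some vertex $x$ has degree $t_i$ and is adjacent only to $0$.

The eigenvalue equation at $x$ shows that every $t_i$-eigenvector of $L$
vanishes at $0$, and so it gives an eigenvector of $L_0$. The vector $e_x$
is an eigenvector of $L_0$ that does not arise in this way. Therefore $t_i$
has multiplicity at least $m_i$ in $L_0$, for every $i$. This accounts for
all the eigenvalues of $L_0$. So $\operatorname{tr}L_0=T$ and $\Delta=T$.
Every edge meets $0$, and $L_0$ is diagonal with the required entries.
\end{proof}

Fix such an $\omega$, with all $m_i\ge100$. Next fix an even integer
$q\ge20\cdot2^K$ and put $\eps=1/q$. Only finitely many multigraphs on $R+1$
vertices have at most $2T$ edges. So we may take $q$ so large that the
following holds.
\begin{itemize}
\item[$(*)$] If the ordered Laplacian eigenvalues of a loopless multigraph
on $R+1$ vertices are within a factor $1+\eps$ of those of the star, then it
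is the star.
\end{itemize}
From now on, asymptotic notation refers to $N\to\infty$, and the implied
constants do not depend on the choice of $H$.

For an even integer $d$, put $a=N-3R-(R+1)d$ and $y=d-2-qa$. Take the least
even $d$ for which $y\ge2$. Then $y$ is even and bounded, and
\[
d=\Theta(N),\qquad d\le N/100,\qquad a=\eps d+O(1).
\]
Put $n=a-\kappa+1$, and let $H$ be a graph from Section~\ref{sec:core} that
is generated by its roots.

\paragraph{The padding.}
Let $\bar X$ be a $y$-regular graph on $a+y$ vertices, each component of
which is either $K_{y+1}$ or $K_{y+2}$ minus a perfect matching. It exists
and is disconnected, because $y+1$ and $y+2$ are coprime and $a$ is large.
Let $X$ be its complement. The \emph{padding} $P$ is the disjoint union of
$X$ and $q-2$ copies of $K_a$. It is $(a-1)$-regular.

\begin{lemma}\label{lem:pad}
Every graph that is cospectral with $P$ is isomorphic to $P$.
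\end{lemma}

\begin{proof}
Such a graph is $(a-1)$-regular and has $q-1$ components. Their sizes are
$a+y_j$, where $y_j\ge0$ and $\sum y_j=y$. The complement of the $j$th
component is $y_j$-regular, so the component has no eigenvalue below
$-1-y_j$. But $X$ has the eigenvalue $-1-y$, as $\bar X$ is disconnected. So
one component has $y_j=y$, and the others are copies of $K_a$.

The complement of this component is cospectral with $\bar X$, whose
eigenvalues lie in $\{y,0,-1,-2\}$. Each of its components therefore has one
positive eigenvalue, and is complete multipartite by Smith's theorem. The
parts are of equal size by regularity, and this size is at most two because
no eigenvalue is below $-2$. The numbers of vertices and of components now
determine the graph.
\end{proof}

\paragraph{The gadgets.}
Let $t$ be a fixed positive even integer. Let $F$ be a graph on $d+3$
vertices with $t$ \emph{branch vertices} of degree $3$, all other vertices
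having degree $2$. We call the complement of $F$ a \emph{$t$-gadget}. The
graph $F$ consists of $3t/2$ \emph{threads}, which join two branch vertices
(possibly equal) through vertices of degree $2$, and perhaps of some
components that are cycles.

Let $B$ be the adjacency matrix of the gadget, and let $\delta$ be the
indicator vector of the branch vertices. With $\xi=z+1/z$ and $x=-1-\xi$,
define
\[
g=\delta^\top(x-B)^{-1}\delta,\qquad
h=\delta^\top(\xi-A(F))^{-1}\delta,\qquad \psi=(x+3)(x-d).
\]
From $(\xi-A(F))\one=(\xi-2)\one-\delta$ we get
\[
\delta^\top(\xi-A(F))^{-1}\one=\frac{t+h}{\xi-2},\qquad
1+\one^\top(\xi-A(F))^{-1}\one=\frac{\psi+t+h}{(\xi-2)^2}.
\]
Since $x-B=-(\xi-A(F)+J)$, the formula for a rank-one update gives
\begin{equation}\label{eq:g}
g=t-\frac{\psi\,(t+h)}{\psi+t+h}.
\end{equation}
The matrix $B=J-I-A(F)$ has exactly one eigenvalue above $2$, its Perron
eigenvalue $\theta\in[d-1,d]$. At $x=\theta$ we have $\psi+t+h=0$ and
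$h=O(1/d)$, and so
\begin{equation}\label{eq:theta}
\theta=d-t/d+O(d^{-2}).
\end{equation}

We also need $h$ in terms of the thread lengths $\ell_e$. Let $z$ be small
and nonzero, and let $f=(\xi-A(F))^{-1}\delta$. On a thread of length $\ell$
from $u$ to $w$, solving the recurrence shows that the value of $f$ next to
$u$ is
\[
zf_u+(z^{-1}-z)\,\frac{z^\ell f_w-z^{2\ell}f_u}{1-z^{2\ell}} .
\]
Let $(Yf)_u$ be the sum of the last fraction over the three thread ends at
$u$. This defines a symmetric $t\times t$ matrix $Y$, with
$(Y\one)_u=\sum_{e\ni u}z^{\ell_e}/(1+z^{\ell_e})$. Here a thread with both
ends at $u$ is counted twice. On the branch vertices, $f$ satisfies
$(I-\beta Y)f=\alpha\one$, where $\alpha=z/(1-2z^2)$ and
$\beta=(1-z^2)/(1-2z^2)$. If all threads have length at least $\ell$, it
follows that
\begin{equation}\label{eq:h}
\frac h\alpha=t+2\beta\sum_e\frac{z^{\ell_e}}{1+z^{\ell_e}}
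+\beta^2\sum_u\Bigl(\sum_{e\ni u}z^{\ell_e}\Bigr)^2+O(|z|^{3\ell}).
\end{equation}

We now fix one $t_i$-gadget $B_i$ for each $i$, and we use the same name for
its adjacency matrix. Its complement $F_i$ has $t_i/2$ components, each
consisting of two branch vertices joined by three threads. The $k=3t_i/2$
thread lengths must add up to $d+3+t_i/2$. We take them to be a common
translate of $2,4,\dots,2^{k-1}$ and of one suitable number in
$[2^k,2^k+k)$. Then the sums $\ell_e+\ell_{e'}$ are distinct for distinct
unordered pairs, where $e=e'$ is allowed. All the lengths are $L_i+O(1)$,
where the shortest one is
\begin{equation}\label{eq:Li}
L_i=\tfrac23\,2^{-i}d+O(1).
\end{equation}

\begin{lemma}\label{lem:gadget}
For large $d$, a $t_i$-gadget with the same Perron eigenvalue as $B_i$ is
isomorphic to $B_i$.
\end{lemma}

\begin{proof}
Let $F$ be the complement of the gadget. At $x=\theta$ both graphs have
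$h=-\psi-t$. Take the corresponding $z$ with $|z|<1$, so that $|z|=O(1/d)$.
Note that an integer polynomial with a bounded sum of absolute coefficients,
whose value at this $z$ is $O(|z|^k)$, has no term of degree less than $k$.

Let $\ell$ be the length of the shortest thread in the two graphs. By
\eqref{eq:h}, their polynomials $\sum_ez^{\ell_e}$ agree in all degrees
below $2\ell$. Hence $\ell=L_i$, and every thread length of $F_i$ occurs in
$F$. Both graphs have $3t_i/2$ threads, so they have the same lengths.
Counting vertices shows that no component of $F$ is a cycle.

The second terms in \eqref{eq:h} now cancel exactly. So the two polynomials
$\sum_u(\sum_{e\ni u}z^{\ell_e})^2$, which have degree less than $3L_i$, are
equal. The coefficient of $z^{2\ell_e}$ shows that the thread $e$ of $F$ has
two distinct ends. The coefficient of $z^{\ell_e+\ell_{e'}}$ is then twice
the number of ends shared by $e$ and $e'$. Hence $F\cong F_i$.
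\end{proof}

\paragraph{The graph $\Gamma$.}
The \emph{core} is the complement of the disjoint union of $H$ and $P$. It
has $(q+1)a+y+2=d+a$ vertices. The roots have degree $d-\omega$ in the core,
and the other vertices have degree $d$. For each $i$ we add $m_i$ copies of
$B_i$, and we join all their branch vertices to the root $v_i$. The result
$\Gamma$ is a connected $d$-regular graph on $d+a+R(d+3)=N$ vertices.

We record two properties of its spectrum. Let $0=\mu_0<\mu_1\le\cdots$ be
the eigenvalues of the Laplacian $dI-A(\Gamma)$. Then
\begin{equation}\label{eq:gap}
\mu_R=O(1/d),\qquad \mu_{R+1}\ge d/2 .
\end{equation}
For the first bound, use the indicator vectors of the core and the gadgets
as test vectors. For the second, note that a graph on $s$ vertices whose
complement has maximum degree $\Delta$ has second smallest Laplacian
eigenvalue at least $s-2\Delta$. Apply this to each of the $R+1$ pieces.

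Next, $A(\Gamma)$ differs by a matrix of bounded rank from $-I-A(F)$, where
$F$ is the disjoint union of $H$, $P$ and the copies of the $F_i$. Deleting
$O(1)$ vertices from $F_i$ leaves $O(1)$ paths, so the eigenvalues of $F_i$,
and of $B_i$, have bounded multiplicity. The graphs $H$ and $X$ together have
$3a+O(1)$ vertices, and the rest of $P$ consists of $O(1)$ cliques. Hence
the multiplicities of the eigenvalues of $A(\Gamma)$ satisfy
\begin{equation}\label{eq:mult}
\operatorname{mult}(0)\ge(d+a)-3a-O(1),\qquad
\operatorname{mult}(\lambda)\le3a+O(1)\quad\text{for }\lambda\ne0 .
\end{equation}

\section{Proof of Theorem \ref{thm:main}}

It remains to prove the following.

\begin{proposition}\label{prop:DS}
For large $N$, every graph that is cospectral with $\Gamma$ is isomorphic to
$\Gamma$.
\end{proposition}

Let us first see that this implies the theorem. By
Propositions~\ref{prop:relate} and~\ref{prop:DS}, the complement of $\Gamma$
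is determined by each of the three spectra. Distinct matrices $S$ give
distinct labeled graphs $\Gamma$. So Proposition~\ref{prop:core} provides at
least $2^{\binom{n-1}2-n}/N!$ isomorphism classes. As $n=\Theta(N)$, this is
at least $2^{cN^2}$.

Suppose that Proposition~\ref{prop:DS} fails for an infinite sequence of
values of $N$, with graphs $\Gamma'$ that are cospectral with $\Gamma$ but
not isomorphic to it. We pass to subsequences freely. The graph $\Gamma'$ is
$d$-regular, and its Laplacian $L=dI-A$, where $A=A(\Gamma')$, satisfies
\eqref{eq:gap}. We recover in turn the pieces of $\Gamma'$, the way in which
they are joined, the gadgets, and the core.

\begin{lemma}\label{lem:partition}
The vertices of $\Gamma'$ can be partitioned into sets $V_0,\dots,V_R$ with
$O(1)$ edges between different sets. The sizes $s_j=|V_j|$ satisfy
$d+1\le s_j\le(1+\eps)d+O(1)$.
\end{lemma}

\begin{proof}
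Let the columns of $U$ be orthonormal eigenvectors for $\mu_0,\dots,\mu_R$,
and let $u_x$ be the row of $U$ at the vertex $x$. The sum of $|u_x-u_y|^2$
over the edges $xy$ is $O(1/d)$. So for some $\rho=O(1/d)$, every $x$ has at
least $d/2$ neighbors $y$ with $|u_x-u_y|\le\rho$. It follows that
$|u_x|=O(d^{-1/2})$, and that a maximal family of rows at mutual distances
above $2\rho$ has at most $2N/d=O(1)$ members. We may assume that these
members, multiplied by $\sqrt d$, converge. Assign each vertex to a member
within distance $2\rho$ of its row, and partition the vertices according to
the limit of that member.

An edge between different parts contributes $\Omega(1/d)$ to the sum above,
so there are $O(1)$ such edges. Each part therefore contains a vertex
together with all its neighbors, and has size at least $d+1$. The indicator
vectors of the parts span a space on which the Rayleigh quotient of $L$ is
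$O(1/d)$. By \eqref{eq:gap} there are at most $R+1$ parts. On the other
hand, $U$ is within $o(1)$ in norm of a matrix whose rows are constant on
the parts, so there are at least $R+1$ parts. Finally, $s_j\le N-R(d+1)$.
\end{proof}

We call the edges between different parts \emph{cut edges}, and we let $C$
be the Laplacian of the graph that they form. Let $E$ be the matrix with
columns $\one_{V_j}/\sqrt{s_j}$, and put
\[
\cL=E^\top(C-C^2/d)E .
\]
The same definitions, and the next lemma, apply to $\Gamma$ with its
partition into the core and the gadgets.

\begin{lemma}\label{lem:expand}
The span of the eigenvectors for $\mu_0,\dots,\mu_R$ has an orthonormal
basis $\tilde U$ with $\tilde U=E+o(1)$ and
$\tilde U^\top L\tilde U=\cL+O(d^{-3})$ in norm.
\end{lemma}

\begin{proof}
We have $LE=CE$, and this matrix has $O(1)$ nonzero entries, each of size
$O(d^{-1/2})$. Thus $\|ACE\|=O(1)$ and $(CE)^\top A(CE)=O(1/d)$. Put
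$W=E-CE/d$. Direct computation gives
\[
LW=ACE/d=O(1/d),\qquad W^\top W=I+O(d^{-2}),
\]
\[
W^\top LW=\cL-d^{-2}(CE)^\top A(CE)=\cL+O(d^{-3}).
\]
Write $W=W_0+W_1$, where $W_0$ is the projection to the span in question. By
\eqref{eq:gap}, $\|W_1\|=O(d^{-2})$, and so $W_1^\top LW_1=O(d^{-3})$. Take
$\tilde U=W_0(W_0^\top W_0)^{-1/2}$.
\end{proof}

\begin{lemma}\label{lem:shape}
The parts can be numbered so that $s_0=d+a$ and the following holds for some
vertices $v_1',\dots,v_K'\in V_0$. For each $i$, exactly $m_i$ of the other
parts induce $t_i$-gadgets, and the branch vertices of these gadgets are
joined to $v_i'$. There are no other cut edges.
\end{lemma}

\begin{proof}
\emph{The quotient.} Contract each part to a vertex. We may assume that the
resulting multigraph is fixed, with Laplacian $L'$, and that
$s_j/d\to\tau_j\in[1,1+\eps]$. Then $d\cL$ tends to
$\diag(\tau)^{-1/2}L'\diag(\tau)^{-1/2}$. By Lemma~\ref{lem:expand}, the
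$k$th eigenvalue of $L'$ lies between $\lim d\mu_k$ and
$(1+\eps)\lim d\mu_k$. The same holds for the star, which is the quotient of
$\Gamma$. By $(*)$, the quotient of $\Gamma'$ is the star. In particular
$\mu_1=\Theta(1/d)$.

Let $V_0$ be the center. For a leaf $j$, let $t(j)$ be the number of its cut
edges. Let $\delta_j\in\Z^{V_j}$ and $w_j\in\Z^{V_0}$ count these edges at
each of their ends. Both vectors are nonnegative with sum $t(j)$, and
$C\one_{V_j}=\delta_j-w_j$. For leaves $j$ and $k$ we therefore have
\begin{equation}\label{eq:entries}
\sqrt{s_js_k}\,\cL_{jk}=
\begin{cases}
t(j)-(|\delta_j|^2+|w_j|^2)/d&\text{if }j=k,\\
-w_j^\top w_k/d&\text{if }j\ne k.
\end{cases}
\end{equation}
The full matrix $(\sqrt{s_js_k}\,\cL_{jk})_{j,k\ge0}$ is symmetric with zero
row sums, so all its principal cofactors are equal. The product of the
nonzero eigenvalues of $\cL$ is this cofactor times $N/\prod_j s_j$. Hence
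\begin{equation}\label{eq:product}
\mu_1\cdots\mu_R=\frac{N\prod_{j\ge1}t(j)}{\prod_{j\ge0}s_j}
\Bigl(1-\frac1d\sum_{j\ge1}\frac{|\delta_j|^2+|w_j|^2}{t(j)}+O(d^{-2})\Bigr).
\end{equation}

\emph{Approximate sizes.} Comparing \eqref{eq:product} for the two graphs
gives $\prod_j(s_j/d)=1+\eps+O(1/d)$. Let $e_*$ be the excess $s_j-d$ of the
largest part, and let $e$ be the total excess of the others. Then
$e_*+e=\eps d+O(1)$ and $e_*=\Omega(d)$. Since
$\prod_j(s_j/d)\ge(1+e_*/d)(1+e/d)$, we get $e=O(1)$. So one $\tau_j$ is
$1+\eps$ and the others are $1$. If the largest part has degree $\Delta$ in
the star, then $d(\mu_1+\dots+\mu_R)\to2T-\Delta\eps/(1+\eps)$. Comparison
with $\Gamma$ gives $\Delta=T$, so the largest part is $V_0$.

Every leaf has $s_j\ge d+3$. Indeed, if $s_j=d+1$, then the vertices of
$V_j$ without cut edges are adjacent twins, and $-1$ is an eigenvalue of $A$
of multiplicity $d-O(1)$ at least. If $s_j=d+2$, then $V_j$ contains
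$d/2-O(1)$ disjoint non-adjacent pairs without cut edges. The difference of
the indicator vectors of two such pairs is an eigenvector for $-2$. Both
cases contradict \eqref{eq:mult}.

\emph{Exact sizes.} We can now write $d\cL=\cL_0+\cL_1/d$, where $\cL_1$ is
bounded and the limit $\cL_0$ is the same for both graphs. The eigenspace
$\cW_i$ of $\cL_0$ for $t_i$ consists of the vectors with zero sum that are
supported on the leaves of class $i$. By first-order perturbation theory,
the $m_i-1$ eigenvalues of $d\cL$ near $t_i$ are $t_i+\nu/d+O(d^{-2})$,
where $\nu$ runs over the eigenvalues of the compression of $\cL_1$ to
$\cW_i$. For $\Gamma$ this compression is $-4t_iI+O(1/d)$, by
\eqref{eq:entries}. By Lemma~\ref{lem:expand}, the same then holds for
$\Gamma'$.

Evaluate the quadratic form at $e_j-e_k$, for distinct leaves $j,k$ of class
$i$. With $\gamma_j=t_i(s_j-d-3)+|\delta_j|^2-t_i$, we obtain
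\[
\gamma_j+\gamma_k+|w_j-w_k|^2=O(1/d).
\]
All three terms are nonnegative integers, so they vanish. Hence $s_j=d+3$
and $\delta_j$ is a $0/1$ vector. This says that $V_j$ induces a
$t_i$-gadget whose branch vertices have one cut edge each. Moreover, $w_j$
depends only on the class of $j$.

\emph{The roots.} The sizes in the two graphs are now equal, and
$|\delta_j|^2=t(j)$ in both. So \eqref{eq:product} gives
$\sum_j|w_j|^2/t(j)=\sum_jt(j)+O(1/d)$. But $|w_j|^2$ is an integer not
exceeding $t(j)^2$, with equality only if $w_j$ is supported on one vertex.
Thus every $w_j$ is supported on one vertex.
\end{proof}

We do not yet claim that the vertices $v_i'$ are distinct.

\begin{lemma}\label{lem:same}
Every gadget of class $i$ in $\Gamma'$ is isomorphic to $B_i$.
\end{lemma}

\begin{proof}
Let $\theta$ be the Perron eigenvalue of $B_i$. In $\Gamma$, the difference
of the Perron vectors of two copies of $B_i$ is an eigenvector. So $\theta$
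is an eigenvalue of $A$ of multiplicity at least $m_i-1$. By
\eqref{eq:theta}, $d-\theta$ accounts for all the $\mu_k$ with
$d\mu_k\to t_i$. By Lemma~\ref{lem:expand}, the $\theta$-eigenspace of $A$
thus has dimension $m_i-1$ and is at angle $o(1)$ from $E\cW_i$. In
particular, each $\theta$-eigenvector is nonzero on some gadget of class
$i$, and on each such gadget some $\theta$-eigenvector is nonzero.

As $m_i\ge3$, some $\theta$-eigenvector vanishes at $v_i'$. Restrict it to a
gadget $V_j$ of class $i$ on which it is nonzero. This shows that $\theta$
is an eigenvalue of the adjacency matrix $B$ of that gadget, and hence its
Perron eigenvalue. Now every $\theta$-eigenvector $f$ of $A$ satisfies
$(\theta-B)f|_{V_j}=f(v_i')\delta_j$. Pairing this with the positive Perron
vector of $B$ gives $f(v_i')=0$. So all $\theta$-eigenvectors vanish at
$v_i'$, and $\theta$ is the Perron eigenvalue of every gadget of class $i$.
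Apply Lemma~\ref{lem:gadget}.
\end{proof}

Let $A_0$ be the adjacency matrix of the core of $\Gamma$, and let $A_0'$ be
that of the subgraph of $\Gamma'$ induced by $V_0$.

\begin{lemma}\label{lem:walks}
The matrices $A_0$ and $A_0'$ are cospectral, and
$(A_0^k)_{v_iv_j}=(A_0'^{\,k})_{v_i'v_j'}$ for all $i,j$ and all $k\ge0$.
\end{lemma}

\begin{proof}
Let $\Phi(x;y_1,\dots,y_K)=\det(x-A_0-\sum_iy_ie_{v_i}e_{v_i}^\top)$, and
define $\Phi'$ in the same way from $\Gamma'$. Both polynomials have degree
at most one in each $y_i$. Let $g_i$ and $h_i$ be the functions $g$ and $h$
of the gadget $B_i$. Taking a Schur complement gives
\[
\det(x-A(\Gamma))=\Phi(x;m_1g_1,\dots,m_Kg_K)\prod_i\det(x-B_i)^{m_i}.
\]
By Lemma~\ref{lem:same}, the same holds for $\Gamma'$ and $\Phi'$. So
$\Phi-\Phi'$ vanishes under the substitution $y_i=m_ig_i$. We show that it
vanishes identically.

The gadgets have bounded nullity, and there are $O(1)$ cut edges. So by
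\eqref{eq:mult}, both $A_0$ and $A_0'$ have rank at most $3a+O(1)$. Hence
$\Phi-\Phi'=x^{s_0-\rho}\Psi$, where $\rho=3a+O(1)$ and $\Psi$ is a
polynomial of degree at most $\rho$ in $x$.

Substitute $x=-1-z-1/z$, and consider orders of vanishing at $z=0$. Let
$g_i^\infty$ be the right side of \eqref{eq:g} with $t=t_i$ and with
$\alpha t_i$ in place of $h$. This is a rational function of $z$ of bounded
degree. By \eqref{eq:h}, the difference
\[
g_i-g_i^\infty=
-\frac{\psi^2\,(h_i-\alpha t_i)}{(\psi+t_i+h_i)(\psi+t_i+\alpha t_i)}
\]
has order exactly $L_i+1$. Expand
\[
\Psi=\sum_{\Omega\subseteq[K]}c_\Omega(z)\prod_{i\in\Omega}(y_i-m_ig_i^\infty).
\]
After multiplication by a polynomial of bounded degree, each $c_\Omega$ is a
Laurent polynomial whose exponents have absolute value at most $\rho+O(1)$.
So if $c_\Omega\ne0$, then at $y_i=m_ig_i$ its term has order within
$\rho+O(1)$ of $\sum_{i\in\Omega}L_i$. By \eqref{eq:Li}, these sums differ
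by at least $\frac23 2^{-K}d-O(1)$ for distinct sets $\Omega$, whereas
$2\rho\le0.3\cdot2^{-K}d+O(1)$. The nonzero terms thus have distinct orders
and cannot cancel. So all the $c_\Omega$ are zero, and $\Phi=\Phi'$.

Setting all $y_i$ to zero shows that $A_0$ and $A_0'$ are cospectral. Put
$G_{ij}=e_{v_i}^\top(x-A_0)^{-1}e_{v_j}$, and define $G'_{ij}$ likewise.
Since $\Phi=\det(x-A_0)\det(I-\diag(y_1,\dots,y_K)G)$, the matrices $G$ and
$G'$ have the same principal minors. Thus $G_{ii}=G'_{ii}$ and
$G_{ij}=\pm G'_{ij}$. As series in $1/x$, these functions have the walk
counts as their coefficients. These are nonnegative, and so $G=G'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:DS}]
By Lemma~\ref{lem:walks}, the map $A_0^ke_{v_i}\mapsto A_0'^{\,k}e_{v_i'}$
preserves inner products, and so it defines an isometry between the spans of
these vectors. The two matrices have the same spectrum on the orthogonal
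complements of the spans. Hence the map extends to an orthogonal matrix $Q$
with $QA_0=A_0'Q$ and $Qe_{v_i}=e_{v_i'}$. We have
\[
(d-A_0)\one=\omega\sum_ie_{v_i},\qquad (d-A_0')\one=\omega\sum_ie_{v_i'},
\]
and $d$ is not an eigenvalue of $A_0$, because $\Gamma$ is connected. So
$Q\one=\one$, and $Q$ also carries $J-I-A_0$ to $J-I-A_0'$.

Recall that $J-I-A_0$ is the adjacency matrix of the disjoint union of $H$
and $P$, and that $H$ is generated by its roots. For a vertex $u$ of $H$,
the vector $e_u$ is thus an integer combination of the vectors
$(J-I-A_0)^ke_{v_i}$. So $Qe_u$ is an integer vector. It has norm $1$ and
coordinate sum $1$, and hence it is a standard basis vector.

It follows that the complement of the subgraph induced by $V_0$ is the
disjoint union of a copy of $H$, with $v_i'$ in the role of $v_i$, and a
graph that is cospectral with $P$. By Lemma~\ref{lem:pad}, the latter is
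isomorphic to $P$. With Lemmas~\ref{lem:shape} and~\ref{lem:same} this gives
$\Gamma'\cong\Gamma$, a contradiction. This proves the proposition, and with
it Theorem~\ref{thm:main}.
\end{proof}

\section{Towards almost all graphs}\label{sec:further}

Theorem~\ref{thm:main} gives the order of magnitude of the exponent. If
almost all graphs are determined by their distance spectrum, then every
$c<1/2$ is admissible. Our method does not come close to this, for two
reasons. First, Proposition~\ref{prop:relate} applies only to very dense
regular graphs, and there are at most $2^{0.05N^2}$ of these. Second,
Lemma~\ref{lem:walks} needs threads that are longer than the rank of the
core, so most of the vertices go to the gadgets and the padding. Extracting
walk counts with gadgets on $o(N)$ vertices would require a different
argument.

We also leave open the corresponding count for the normalized distance
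Laplacian, the fourth matrix surveyed in \cite{HR}. In view of
Proposition~\ref{prop:DS}, it would be enough to extend
Proposition~\ref{prop:relate} to that matrix.

\end{document}
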